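\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Cor}[Thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[Thm]{Definition}
\newtheorem{remark}[Thm]{Remark}

\newcommand{\CC}{\mathbb C}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\LL}{\mathbb L}
\newcommand{\cA}{\mathcal A}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cM}{\mathcal M}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\sG}{\mathsf G}
\newcommand{\Gev}{\mathsf G^{\rm ev}}
\newcommand{\Godd}{\mathsf G^{\rm odd}}
\newcommand{\Ht}{H_{\rm top}}
\newcommand{\Mod}{\operatorname{Mod}}
\newcommand{\Sp}{\operatorname{Sp}}
\newcommand{\GL}{\operatorname{GL}}
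\newcommand{\SL}{\operatorname{SL}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Or}{\operatorname{Or}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\la}{\longrightarrow}
\newcommand{\ov}{\overline}

\begin{document}

\title{Theta-characteristics and the odd graph complex}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the homology of Kontsevich's odd graph complex is the top weight cohomology of the moduli space of even theta-characteristics, with coefficients in a canonical local system of order four. This holds in every genus and degree, and with any number of marked points. In particular, the primitive finite type invariants of knots and of homology spheres are cohomology classes on these moduli spaces. We obtain a parallel description of the cohomology of $\SL_g(\ZZ)$ in terms of abelian varieties.
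\end{abstract}

\maketitle

\noindent MSC (2020): 14H10, 14T20, 18G85, 57K16.

\noindent Keywords: Moduli space, theta-characteristic, graph complex, top weight cohomology.

\section{Introduction}

Let $\cM_{g,n}$ be the moduli stack of smooth complex curves of genus $g\ge1$ with $n$ marked points, and let $d=3g-3+n$ be its dimension. The square roots of the canonical bundles of these curves, or theta-characteristics, form a finite \'etale cover of $\cM_{g,n}$. It has two components, $\cS^+_{g,n}$ and $\cS^-_{g,n}$, distinguished by the parity of the number of sections \cite{At,Mu}. The cohomology of each of these spaces has a weight filtration, and we write $\Ht^*$ for its quotient of weight $2d$, the highest that can occur.

Consider now graphs of genus $g$. Kontsevich \cite{K1,K2} made two chain complexes out of them, which differ in the meaning of an orientation of a graph $G$. In the \emph{even} complex $\Gev_{g,n}$ it is an ordering of the edges up to even permutations. In the \emph{odd} complex $\Godd_{g,n}$ one also orients $H^1(G,\RR)$. Chan, Galatius and Payne \cite{CGP1,CGP2} showed by tropical methods that the even complex computes $\Ht^*(\cM_{g,n})$, for $(g,n)\neq(1,1)$. The odd complex is the one that arises in Chern--Simons theory: its homology in the highest degree classifies the primitive finite type invariants of knots and of homology spheres. It is natural to look for an odd counterpart of the theorem of Chan, Galatius and Payne, with the extra sign supplied by a local system of rank one. For $g\ge 3$ there is no non-trivial such local system on $\cM_{g,n}$, because the mapping class group is perfect.

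In this paper we find this counterpart on the moduli space of theta-characteristics. The square of a theta function transforms with a multiplier of order four, which defines a local system $\LL$ of rank one on $\cS^\pm_{g,n}$. Our main result, Theorem~\ref{thm:main}, gives for every $p$
\[
\Ht^{2d-p}(\cS^+_{g,n};\LL)\cong H_p(\Godd_{g,n}),
\qquad
\Ht^{2d-p}(\cS^+_{g,n};\LL^{2})\cong H_p(\Gev_{g,n}),
\]
and shows that the corresponding groups of $\cS^-_{g,n}$ vanish. Thus both graph complexes live on one moduli space, and each accounts for all of its top weight cohomology with the appropriate coefficients.

Our starting point is the work of Caporaso, Melo and Pacini \cite{CMP1,CMP2}. Extending a result of Zharkov \cite{Z}, they prove that a tropical curve has no non-effective theta-characteristic if some vertex has positive weight, and exactly one otherwise. We show that $\LL$ detects this dichotomy. Near a boundary stratum whose tropical theta-characteristic is effective, $\LL$ has monodromy of order four, and the stratum contributes nothing. The remaining strata correspond bijectively to graphs without weights, and near them $\LL$ is the determinant of $H^1(G)$.

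In Corollary~\ref{cor:knots} we deduce a description of the primitive finite type invariants as classes of middle degree on $\cS^+_{g,n}$. In particular $H^{3g-3}(\cS_g^+;\LL)\ne0$ for every $g\geq2$. With constant coefficients the effective strata do contribute, and we do not determine the top weight cohomology. We prove in Proposition~\ref{prop:const} that it contains two copies of that of $\cM_{g,n}$. This gives exponentially many independent classes in $H^{4g-6}(\cS_g^+;\CC)$ beyond those pulled back from $\cM_g$.

In the last part of the paper we treat abelian varieties with a theta-characteristic. Here the twisted top weight cohomology is the whole cohomology of $\GL_g(\ZZ)$, with trivial or determinant coefficients (Theorem~\ref{thm:av}).

The passage from top weight cohomology to a boundary complex is taken from \cite{CGP1}; it was applied to $\cA_g$ in \cite{BBCMMW}. The vanishing argument is modelled on the classical fact that a cusp carries no Eisenstein series if the multiplier is non-trivial on its unipotent stabilizer. Hainaut and Petersen \cite{HP} relate the top weight cohomology of $\cM_{g,n}$ to the handlebody group, a subgroup of infinite index in the mapping class group on which $\det H^1(G)$ does define a character. Brown, Hu and Panzer \cite{BHP} relate the odd complex to the cohomology of $\GL_g(\ZZ)$ by means of differential forms. We know of no earlier identification of odd graph homology with the top weight cohomology of a moduli space of curves.

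\section{Preliminaries}

Throughout, $g\geq1$ and $2g-2+n>0$, and we omit $n$ when it is zero. We write $\det M$ for the top exterior power of $M$, and $M_\Pi$ for the coinvariants of a group $\Pi$ acting on $M$.

\subsection{Graphs}\label{ss:graphs}
Graphs $G=(V,E)$ are connected, may have loops and multiple edges, and carry $n$ labelled legs, which are not counted as edges. Isomorphisms act on half-edges and preserve the labels. A weighted graph $(G,w)$, with $w\colon V\to\ZZ_{\ge0}$, has genus $b_1(G)+\sum_v w(v)$. It is \emph{stable} if $2w(v)-2+\operatorname{val}(v)>0$ for all $v$, where legs count in the valence, and \emph{pure} if $w=0$.

For an integer $k\geq0$ we set
\[
\Or_k(G):=\det(\CC^E)\otimes\bigl(\det H^1(G,\CC)\bigr)^{\otimes k}.
\]
The chain complex $\sG^k_{g,n}$ is given in degree $p$ by $\bigoplus_G\Or_k(G)_{\Aut(G)}$, where $G$ runs over the isomorphism classes of pure stable graphs of genus $g$ with $p$ edges. Its differential is
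\[
\partial[G,\,e_1\wedge\dots\wedge e_p\otimes o]=
\sum_{e_i\text{ not a loop}}(-1)^{i-1}[G/e_i,\,e_1\wedge\dots\widehat{e_i}\dots\wedge e_p\otimes o],
\]
where the contraction of $e_i$ is used to identify $H^1(G/e_i)$ with $H^1(G)$. The square of $\det H^1(G,\ZZ)$ has a canonical generator, so $\sG^k_{g,n}$ depends only on the parity of $k$. The two resulting complexes are $\Gev_{g,n}$ and $\Godd_{g,n}$. For $n=0$ they compute, up to duality and regrading, the genus $g$ part of the cohomology of the complexes $\mathsf{GC}_2$ and $\mathsf{GC}_3$ of \cite{W}.

\subsection{Tropical theta-characteristics}\label{ss:trop}
A subset $P\subset E$ is \emph{cyclic} if every vertex meets an even number of its half-edges. By \cite[Prop.~3.3 and Thm.~3.7]{CMP2}, the theta-characteristics $[T_P]$ of a tropical curve of type $(G,w)$ are indexed by the cyclic subsets, and $[T_P]$ is effective unless $w=0$ and $P=\emptyset$. Accordingly, with or without legs, we call a triple $(G,w,P)$ \emph{non-effective} if $w=0$ and $P=\emptyset$, and \emph{effective} otherwise.

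\subsection{Multicurves}\label{ss:multi}
Fix a closed oriented surface $\Sigma$ of genus $g$ with $n$ marked points. Let $\Mod$ be its mapping class group, fixing each marked point, and let $\cT$ be its Teichm\"uller space. The group $\Mod$ surjects onto the symplectic group $\Sp(H)$ of $H:=H_1(\Sigma,\ZZ)$. The Dehn twist about a curve of class $v$ acts as the transvection $t_v(x)=x+(v\cdot x)v$, and $v$ is primitive if it is nonzero. A \emph{Lagrangian} is a saturated isotropic sublattice of $H$ of rank $g$. Any basis of a Lagrangian extends to a symplectic basis of $H$.

A \emph{multicurve} $\sigma$ is a set, possibly empty, of distinct isotopy classes of essential simple closed curves on the marked surface which have disjoint representatives. Its dual graph $(G_\sigma,w_\sigma)$ has an edge for each curve, and a vertex for each component of the complement, weighted by its genus. Removing a curve from $\sigma$ contracts the corresponding edge; if the edge is a loop, the weight of its vertex goes up by one. By the classification of surfaces, every stable graph of genus $g$ is a dual graph, and every isomorphism between dual graphs is induced by an element of $\Mod$ (see \cite[Sect.~1.3]{FM}).

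There is a collapsing map $\Sigma\to G_\sigma$, which is surjective on $H_1$. Pull-back and Poincar\'e duality therefore identify $H^1(G_\sigma,\ZZ)$ with a saturated isotropic sublattice
\begin{equation}\label{eq:Lambda}
H^1(G_\sigma,\ZZ)\cong\Lambda_\sigma\subset H,
\end{equation}
namely the span of the classes of the curves of $\sigma$. This identification is compatible with mapping classes and with contractions. The lattice $\Lambda_\sigma$ is a Lagrangian exactly when $w_\sigma=0$. It does not change if we remove a curve whose edge is not a loop.

We denote by $C_*$ the complex with $C_p=\bigoplus_{|\sigma|=p}\det(\CC^\sigma)$ for $p\geq0$, and
\[
\partial(c_1\wedge\dots\wedge c_p)=\sum_i(-1)^{i-1}c_1\wedge\dots\widehat{c_i}\dots\wedge c_p .
\]
Up to a shift, it is the augmented chain complex of the curve complex.

\subsection{Quadratic forms}
By a \emph{quadratic form} we mean a function $q\colon H/2H\to\ZZ/2\ZZ$ such that
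\begin{equation}\label{eq:q}
q(x+y)=q(x)+q(y)+x\cdot y.
\end{equation}
It is \emph{even} or \emph{odd} according to its Arf invariant $\sum_i q(a_i)q(b_i)$, where $a_i,b_i$ is a symplectic basis. The forms of each parity make up one orbit of $\Sp(H)$. A form vanishing on a Lagrangian is even. From \eqref{eq:q} we get
\begin{equation}\label{eq:twist}
q(t_v(x))=q(x)+(1+q(v))\,(v\cdot x).
\end{equation}

We write $\Sp(q)\subset\Sp(H)$ and $\Mod(q)\subset\Mod$ for the stabilizers of $q$. Theta-characteristics correspond naturally to quadratic forms of the same parity \cite{At,Mu}. Hence, for $q$ even or odd respectively,
\[
\cS^\pm_{g,n}=[\cT/\Mod(q)].
\]

\section{The theta multiplier}

Choose a symplectic basis $a_1,\dots,a_g,b_1,\dots,b_g$ of $H$. Given a quadratic form $q$, define $\epsilon,\delta\in\{0,1\}^g$ by $\epsilon_j=q(a_j)$ and $\delta_j=q(b_j)$. For $z\in\CC^g$ and $\tau$ in the Siegel upper half space $\mathbb H_g$, put
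\[
\theta_q(z,\tau)=\sum_{m\in\ZZ^g+\epsilon/2}\exp\bigl(\pi i\,m^t\tau m+2\pi i\,m^t(z+\delta/2)\bigr).
\]
A matrix $\gamma=\left(\begin{smallmatrix}A&B\\C&D\end{smallmatrix}\right)\in\Sp(H)$ acts on the right on functions of $(z,\tau)$ by
\[
(F|\gamma)(z,\tau)=\frac{\exp\bigl(-2\pi i\,z^t(C\tau+D)^{-1}Cz\bigr)}{\det(C\tau+D)}\,
F\bigl(((C\tau+D)^t)^{-1}z,\ \gamma\tau\bigr).
\]
The transformation formula for theta functions \cite[Ch.~V, \S1]{Ig}, once squared, says that $\theta^2_{\gamma q}|\gamma$ is $\theta_q^2$ times a fourth root of unity. Here $\gamma q=q\circ\gamma^{-1}$.

\begin{defi}
The \emph{theta multiplier} of $q$ is the character $\chi=\chi_q\colon\Sp(q)\to\mu_4$ defined by $\theta_q^2|\gamma=\chi(\gamma)\,\theta_q^2$.
\end{defi}

Since $\Sp(H)$ permutes the lines $\CC\theta_q^2$, we have $\chi_{\gamma q}(\gamma\gamma'\gamma^{-1})=\chi_q(\gamma')$ for $\gamma'\in\Sp(q)$. In other words, $\chi$ does not depend on the symplectic basis. We need its value on two kinds of elements.

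\begin{Lem}\label{lem:chi}
Let $q$ be a quadratic form.
\begin{enumerate}
\item\label{chi1} If $v\in H$ is primitive and $q(v)=1$, then $t_v\in\Sp(q)$ and $\chi(t_v)=\pm i$.
\item\label{chi2} If $q$ vanishes on a Lagrangian $\Lambda$, and $\gamma\in\Sp(q)$ preserves $\Lambda$, then $\chi(\gamma)=\det(\gamma|_\Lambda)$.
\end{enumerate}
\end{Lem}

\begin{proof}
In \eqref{chi1}, the transvection preserves $q$ by \eqref{eq:twist}. Choose the basis so that $a_1=v$. Then $t_v$ or its inverse acts by $\tau_{11}\mapsto\tau_{11}+1$, which multiplies the term of index $m$ in $\theta_q$ by $\exp(\pi i\,m_1^2)$. As $m_1\in\ZZ+\frac12$, we have $m_1^2\in2\ZZ+\frac14$. Thus $\theta_q^2$ is multiplied by $i$.

For \eqref{chi2}, choose the basis so that $a_1,\dots,a_g$ span $\Lambda$. Then $\epsilon=0$, the matrix $\gamma$ has $C=0$, and $\det D=\det A=\det(\gamma|_\Lambda)=\pm1$. By definition,
\[
\theta_q^2(0,\gamma\tau)=\chi(\gamma)\det(D)\,\theta_q^2(0,\tau).
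\]
Take $\tau=isI$, so that $\operatorname{Im}\gamma\tau=sAA^t$, and let $s\to+\infty$. Both theta series tend to their term of index $m=0$, which is $1$. Hence $\chi(\gamma)\det D=1$.
\end{proof}

Part \eqref{chi2} will be used in the following form.

\begin{Lem}\label{lem:orient}
One can choose a nonzero vector $o_\Lambda\in\det(\Lambda\otimes\CC)$ for every Lagrangian $\Lambda$ on which $q$ vanishes, in such a way that
\[
\gamma\,o_\Lambda=\chi(\gamma)\,o_{\gamma\Lambda}\qquad\text{for all }\gamma\in\Sp(q).
\]
\end{Lem}

\begin{proof}
Choose $o_\Lambda$ arbitrarily for one $\Lambda$ in each orbit, and set $o_{\gamma\Lambda}=\chi(\gamma)^{-1}\gamma\,o_\Lambda$. By Lemma~\ref{lem:chi}\eqref{chi2} the right hand side depends only on $\gamma\Lambda$.
\end{proof}

By \eqref{eq:q}, the form $q$ takes the value $1$ on at least one of $a_1$, $b_1$, $a_1+b_1$. Hence $\chi$ has order exactly four. We regard it also as a character of $\Mod(q)$. Let $\CC_k$ be the representation with character $\chi^k$, and let $\LL^k$ be the corresponding local system on $\cS^\pm_{g,n}$. The kernel of $\chi$ defines a cyclic \'etale cover $\cX^\pm_{g,n}\to\cS^\pm_{g,n}$ of degree four, and
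\begin{equation}\label{eq:isotypic}
H^*(\cS^\pm_{g,n};\LL^k)=\bigl(H^*(\cX^\pm_{g,n};\CC)\otimes\CC_k\bigr)^{\mu_4}.
\end{equation}
The weight filtration on the left is the one induced from $\cX^\pm_{g,n}$.

\section{Top weight cohomology of the moduli space of theta-characteristics}

\subsection{Reduction to multicurves}
We use the following theorem \cite[Thm.~5.8]{CGP1}. Let $\cY$ be a smooth Deligne--Mumford stack of dimension $d$, with a normal crossings compactification. For $p\geq0$, consider the pairs formed by a point lying on exactly $p$ local branches of the boundary and an ordering of these branches. Let $B_p$ be the complex vector space spanned by the connected components of the space of such pairs, modulo the rule that reordering the branches multiplies a generator by the sign of the permutation. The alternating sum over the ways of forgetting a branch makes $B_*$ a complex, and there is a natural isomorphism
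\begin{equation}\label{eq:CGP}
\Ht^{2d-p}(\cY;\CC)\cong H_p(B_*).
\end{equation}

\begin{Prop}\label{prop:curves}
For all $k$ and $p$ we have
\[
\Ht^{2d-p}(\cS^\pm_{g,n};\LL^k)\cong H_p\bigl((C_*\otimes\CC_k)_{\Mod(q)}\bigr).
\]
\end{Prop}

\begin{proof}
Put $\Pi=\ker\chi\subset\Mod(q)$ and $\cY=\cX^\pm_{g,n}$. Choose $N\geq1$ such that the $N$-th power of every element of $\Mod$ lies in $\Pi$. Let $\cM'$ be the stack obtained from $\ov\cM_{g,n}$ by extracting an $N$-th root of each local branch of the boundary \cite[Thm.~4.1]{MO}. It is again a normal crossings compactification of $\cM_{g,n}$. In a small chart of $\cM'$, the fundamental group of the complement of the boundary is generated by $N$-th powers of Dehn twists. These act trivially on $\Mod/\Pi$. Therefore $\cY$ extends to a finite \'etale cover $\ov\cY$ of $\cM'$, and we apply \eqref{eq:CGP} to this compactification.

Recall the structure of the boundary of $\ov\cM_{g,n}$ (see \cite{HK}). Its strata, with ordered branches, are indexed by the $\Mod$-orbits of ordered multicurves. Take a tubular neighborhood of the stratum of $\sigma$ and remove the boundary. The fundamental group of this set has image in $\Mod$ equal to the stabilizer $\Mod_\sigma$ of the ordered multicurve $\sigma$. The strata of $\ov\cY$, with ordered branches, that lie over the stratum of $\sigma$ thus correspond to the double cosets $\Pi\backslash\Mod/\Mod_\sigma$, that is, to the $\Pi$-orbits in $\Mod\cdot\,\sigma$. Forgetting a branch corresponds to removing a curve.

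It follows that $B_*=(C_*)_\Pi$, compatibly with the action of $\mu_4=\Mod(q)/\Pi$. We conclude by \eqref{eq:isotypic}, since invariants and coinvariants of a finite group agree.
\end{proof}

\subsection{Effective and non-effective multicurves}
Fix a quadratic form $q$. For a multicurve $\sigma$, consider the set of edges
\[
P_\sigma:=\{c\in\sigma:\ q(c)=1\}.
\]
The form $q$ is additive on $\Lambda_\sigma$, and the boundary of each component of $\Sigma\smallsetminus\sigma$ is homologous to zero. Hence $P_\sigma$ is cyclic. We call $\sigma$ \emph{effective} or \emph{non-effective} when the triple $(G_\sigma,w_\sigma,P_\sigma)$ is so, in the sense of Subsection~\ref{ss:trop}. Equivalently, $\sigma$ is non-effective if and only if $\Lambda_\sigma$ is a Lagrangian on which $q$ vanishes.

\begin{Lem}\label{lem:eff}
A multicurve $\sigma$ is effective if and only if there is a simple closed curve $c$, disjoint from $\sigma$, such that $q(c)=1$. In particular, every subset of an effective multicurve is effective.
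\end{Lem}

\begin{proof}
If $P_\sigma\neq\emptyset$, take a parallel copy of one of its curves. If $w_\sigma\ne0$, the complement of $\sigma$ contains a torus with one hole. This torus contains simple closed curves of classes $x$, $y$ and $x+y$, with $x\cdot y=1$, and $q$ is nonzero on one of them by \eqref{eq:q}.

Conversely, suppose that $\sigma$ is non-effective. The class of a curve disjoint from $\sigma$ lies in $\Lambda_\sigma^\perp=\Lambda_\sigma$, so $q$ vanishes on it.
\end{proof}

\begin{Lem}\label{lem:noneff}
Suppose that $q$ is even.
\begin{enumerate}
\item\label{ne1} Every pure stable graph of genus $g$ is the dual graph of a non-effective multicurve.
\item\label{ne2} If $\sigma$ and $\sigma'$ are non-effective, every isomorphism $G_\sigma\to G_{\sigma'}$ is induced by an element of $\Mod(q)$.
\end{enumerate}
\end{Lem}

\begin{proof}
For \eqref{ne1}, let $\sigma_0$ be any multicurve with the given dual graph. Extending a basis of $\Lambda_{\sigma_0}$ to a symplectic basis, we find a form $q_0$ vanishing on $\Lambda_{\sigma_0}$. It is even, so $q=\gamma q_0$ for some $\gamma\in\Mod$. Then $\gamma\sigma_0$ is non-effective.

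For \eqref{ne2}, let $\gamma\in\Mod$ induce the given isomorphism. The forms $\gamma q$ and $q$ both vanish on the Lagrangian $\Lambda_{\sigma'}$. Their difference is linear by \eqref{eq:q}, so it equals $x\mapsto v\cdot x$ for some $v\in\Lambda_{\sigma'}$. Since the curves of $\sigma'$ span $\Lambda_{\sigma'}$, there is a subset $R\subset\sigma'$ such that $v\equiv\sum_{c\in R}c$ modulo $2H$.

By \eqref{eq:twist}, the Dehn twist about $c\in\sigma'$ adds the function $x\mapsto c\cdot x$ to any form vanishing on $\Lambda_{\sigma'}$, and the new form still vanishes on $\Lambda_{\sigma'}$. Hence the product $t$ of the twists about the curves of $R$ takes $\gamma q$ to $q$. As $t$ acts trivially on $G_{\sigma'}$, the element $t\gamma\in\Mod(q)$ is as required.
\end{proof}

\subsection{Twisted coefficients}
We can now prove our main result.

\begin{Thm}\label{thm:main}
Let $k\in\{1,2,3\}$. The following hold for every $p$.
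\begin{enumerate}
\item\label{main1} There is an isomorphism, equivariant for permutations of the marked points,
\[
\Ht^{2d-p}(\cS^+_{g,n};\LL^k)\cong
\begin{cases}
H_p(\Godd_{g,n})&\text{if }k=1\text{ or }k=3,\\
H_p(\Gev_{g,n})&\text{if }k=2.
\end{cases}
\]
\item\label{main2} $\Ht^{2d-p}(\cS^-_{g,n};\LL^k)=0$.
\end{enumerate}
\end{Thm}

\begin{proof}
We compute the complex of Proposition~\ref{prop:curves}. For a multicurve $\sigma$, let $\Pi_\sigma$ be the stabilizer of the set $\sigma$ in $\Mod(q)$, and let $L_\sigma$ be the line $\det(\CC^\sigma)\otimes\CC_k$. Then
\begin{equation}\label{eq:sum}
(C_*\otimes\CC_k)_{\Mod(q)}=\bigoplus_\sigma\,(L_\sigma)_{\Pi_\sigma},
\end{equation}
with one summand for each $\Mod(q)$-orbit of multicurves.

Suppose that $\sigma$ is effective, and let $c$ be the curve given by Lemma~\ref{lem:eff}. Its class is nonzero, hence primitive. The Dehn twist about $c$ fixes every curve of $\sigma$. By Lemma~\ref{lem:chi}\eqref{chi1} it lies in $\Pi_\sigma$ and acts on $L_\sigma$ by $(\pm i)^k\neq1$. Therefore the summand of $\sigma$ is zero. If $q$ is odd, it vanishes on no Lagrangian, so every multicurve is effective. This proves \eqref{main2}.

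Let now $q$ be even, and fix vectors $o_\Lambda$ as in Lemma~\ref{lem:orient}. If $\sigma$ is non-effective, \eqref{eq:Lambda} allows us to view $o_\sigma:=o_{\Lambda_\sigma}$ as a generator of $\det H^1(G_\sigma,\CC)$. We define a linear map
\[
\Phi\colon C_*\otimes\CC_k\la\sG^k_{g,n}
\]
which is zero on $L_\sigma$ for effective $\sigma$, and for non-effective $\sigma=\{c_1,\dots,c_p\}$ is given by
\[
\Phi(c_1\wedge\dots\wedge c_p\otimes1)=[G_\sigma,\ c_1\wedge\dots\wedge c_p\otimes o_\sigma^{\otimes k}].
\]

Let us check that $\Phi$ is a map of complexes. If $\sigma$ is effective, so are its subsets, and both $\Phi\partial$ and $\partial\Phi$ vanish on $L_\sigma$. Suppose that $\sigma$ is non-effective. If $c_i$ is a loop of $G_\sigma$, its removal creates a vertex of positive weight. The resulting multicurve is effective, and is killed by $\Phi$. If $c_i$ is not a loop, then $\sigma\smallsetminus\{c_i\}$ has dual graph $G_\sigma/c_i$ and the same Lagrangian as $\sigma$. It is therefore non-effective, with the same vector $o_\sigma$. These are exactly the terms in the differential of $\sG^k_{g,n}$.

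Next, let $\gamma\in\Mod(q)$ and let $\sigma$ be non-effective. We have
\[
\begin{aligned}
\Phi\bigl(\gamma(c_1\wedge\dots\wedge c_p\otimes1)\bigr)
&=[G_{\gamma\sigma},\ \gamma c_1\wedge\dots\wedge\gamma c_p\otimes\chi(\gamma)^k\,o_{\gamma\sigma}^{\otimes k}]\\
&=[G_{\gamma\sigma},\ \gamma c_1\wedge\dots\wedge\gamma c_p\otimes(\gamma\,o_\sigma)^{\otimes k}]\\
&=\Phi(c_1\wedge\dots\wedge c_p\otimes1),
\end{aligned}
\]
where the last equality comes from the isomorphism $G_\sigma\to G_{\gamma\sigma}$ induced by $\gamma$. Hence $\Phi$ descends to the complex \eqref{eq:sum}.

It remains to see that the induced map is bijective. By Lemma~\ref{lem:noneff}, the orbits of non-effective multicurves correspond bijectively to the isomorphism classes of pure stable graphs, and for each such $\sigma$ the homomorphism $\Pi_\sigma\to\Aut(G_\sigma)$ is surjective. The computation above shows that the isomorphism of lines $L_\sigma\to\Or_k(G_\sigma)$ used to define $\Phi$ is equivariant for this homomorphism. It thus induces an isomorphism
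\[
(L_\sigma)_{\Pi_\sigma}\cong\Or_k(G_\sigma)_{\Aut(G_\sigma)}.
\]
So \eqref{eq:sum} is isomorphic to $\sG^k_{g,n}$ as a complex.

Finally, every permutation of the marked points is induced by a homeomorphism of $\Sigma$ supported in a disc. Such a homeomorphism acts trivially on $H$, so it preserves $q$ and all the vectors $o_\Lambda$. On dual graphs it relabels the legs. This gives the equivariance and completes the proof of \eqref{main1}.
\end{proof}

\begin{remark}
For large $g$, no cover of $\cM_g$ of smaller degree would do. By \cite{BGP}, for $g\geq3$ the only proper subgroups of $\Mod$ of index at most $2^{g-1}(2^g+1)$ are the groups $\Mod(q)$. By \cite{Ha2}, their abelianization is $\ZZ/4\ZZ$ when $g$ is large. In that range Theorem~\ref{thm:main} treats every non-trivial local system of rank one on every connected cover whose degree is at most that of $\cS_g^+$.
\end{remark}

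\subsection{Constant coefficients}
The non-effective multicurves also give classes when $k=0$. Consider the complex $K_*:=(C_*)_{\Mod}$, which is spanned by all the stable weighted graphs and computes $\Ht^*(\cM_{g,n};\CC)$. Let $K^{w}_*$ be the subcomplex spanned by the graphs that are not pure, and $K_*^{lw}$ the one spanned by those that are not pure or have a loop. By \cite[Thm.~1.1]{CGP2}, both are acyclic if $(g,n)\ne(1,1)$. Note that $K_*/K_*^w=\Gev_{g,n}$.

\begin{Prop}\label{prop:const}
If $(g,n)\neq(1,1)$, then for every $j$ the space $\Ht^j(\cS^+_{g,n};\CC)$ has a direct summand isomorphic to $\Ht^j(\cM_{g,n};\CC)^{\oplus2}$.
\end{Prop}

\begin{proof}
Say that a multicurve with pure dual graph has type $0$ if it is non-effective, and type $1$ otherwise. The type depends only on $\Lambda_\sigma$, so it is preserved when we remove a curve that is not a loop. For $s=0,1$ we thus have a map of complexes
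\[
\Phi_s\colon(C_*)_{\Mod(q)}\la\Gev_{g,n},
\]
sending each multicurve of type $s$ to its dual graph and all other multicurves to zero. It suffices to show that $(\Phi_0,\Phi_1)$ is surjective on homology.

A graph with two parallel edges is zero in $K_*$. Hence the pure graphs without loops span a subcomplex $A_*$, and $K_*=A_*\oplus K_*^{lw}$. It follows that every homology class of $\Gev_{g,n}$ is represented by a cycle $z\in A_*$. Apply to $z$ the transfer, which is the map of complexes
\[
K_*\la(C_*)_{\Mod(q)},\qquad x\longmapsto\sum_{\gamma\in\Mod(q)\backslash\Mod}\gamma x .
\]
Write the result as $z_0+z_1$, according to type. The graphs involved have no loops, so $\partial z_s$ is a combination of multicurves of type $s$. From $\partial z_0+\partial z_1=0$ we conclude that $z_0$ and $z_1$ are both cycles.

As $\gamma$ runs over the cosets, $\gamma^{-1}q$ runs over the $2^{g-1}(2^g+1)$ even forms. Exactly $2^g$ of them vanish on a given Lagrangian; this is the count of lifts of the non-effective theta-characteristic in \cite{JL}. Therefore $(\Phi_0,\Phi_1)$ sends $z_0$ to $(2^gz,\,0)$ and $z_1$ to $(0,\,2^{g-1}(2^g-1)z)$.
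\end{proof}

The dimension of $\Ht^{4g-6}(\cM_g;\CC)$ grows at least exponentially in $g$, by \cite{CGP1}. Hence so do the dimensions of $H^{4g-6}(\cS_g^+;\LL^2)$ and of the cokernel of the pull-back $H^{4g-6}(\cM_g;\CC)\to H^{4g-6}(\cS^+_g;\CC)$.

\section{Finite type invariants}

A \emph{Jacobi diagram} is a connected graph with vertices of valence one or three, together with a cyclic order of the half-edges at each trivalent vertex. Let $\cJ_{g,n}$ be the complex vector space spanned by the Jacobi diagrams with first Betti number $g$ and $n$ labelled univalent vertices, modulo the antisymmetry and IHX relations \cite{BN}.

The complex $\Godd_{g,n}$ vanishes above degree $d$, and in degree $d$ it is spanned by trivalent graphs. It is well known that its cycles of degree $d$ are the functionals on Jacobi diagrams satisfying the IHX relation; see \cite{K2,CV}, and \cite{AT} for graphs with legs. With our conventions, as representations of $S_n$,
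\begin{equation}\label{eq:Jacobi}
H_d(\Godd_{g,n})\cong\cJ_{g,n}^\vee\otimes\sgn.
\end{equation}
To account for the sign, turn the legs of a trivalent graph $G$ into edges ending at univalent vertices, and call $\ov E$ the enlarged set of edges. All valences are now odd, so a choice of cyclic orders at the vertices amounts to an orientation of $\RR^{\ov E}\oplus H^1(G,\RR)$ \cite[Sect.~2.3]{CV}. The line $\Or_1(G)$ differs from the complexified determinant of this space by the determinant of the set of legs.

Let $\mathcal P_m$ be the space of complex valued Vassiliev invariants of knots which have order at most $m$ and are additive under connected sum, modulo those of smaller order. By \cite{K3,BN}, for $m\geq2$ it is dual to the space of Jacobi diagrams with $2m$ vertices, at least one of them univalent, and without labels. Define $\mathcal Q_m$ in the same way from the finite type invariants of integral homology $3$-spheres of order at most $3m$. By \cite{GO,Le} we have $\mathcal Q_m\cong\cJ_{m+1,0}^\vee$.

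\begin{Cor}\label{cor:knots}
The following properties hold.
\begin{enumerate}
\item\label{k1} $\Ht^{3g-3+n}(\cS^+_{g,n};\LL)\cong\cJ_{g,n}^\vee\otimes\sgn$ as representations of $S_n$.
\item\label{k2} For every $m\geq2$,
\[
\mathcal P_m\cong\bigoplus_{\substack{g,n\geq1\\ g+n=m+1}}\Ht^{3g-3+n}(\cS^+_{g,n};\LL)^{\sgn},
\]
where the superscript denotes the part on which $S_n$ acts by the sign.
\item\label{k3} For every $g\geq2$ we have $\Ht^{3g-3}(\cS_g^+;\LL)\cong\mathcal Q_{g-1}\neq0$.
\end{enumerate}
\end{Cor}

\begin{proof}
Part \eqref{k1} is Theorem~\ref{thm:main} for $p=d$, combined with \eqref{eq:Jacobi}.

A diagram in $\cJ_{g,n}$ has $2(g+n-1)$ vertices, and forgetting the labels means taking $S_n$-coinvariants. An unlabelled tree with at least three leaves is zero by antisymmetry, since two of its leaves have a common neighbor. So only $g\geq1$ contributes, and \eqref{k2} follows from \eqref{k1}.

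In \eqref{k3} it remains to see that $\cJ_{g,0}\neq0$. The structure constants $\varepsilon_{abc}$ of $\mathfrak{so}_3$ define a functional on $\cJ_{g,0}$, by contraction of indices along the edges. Consider a circle along which $g-1$ double edges have been inserted. Since $\sum_{b,c}\varepsilon_{abc}\varepsilon_{a'bc}=2\delta_{aa'}$, the value of the functional on this diagram is $\pm3\cdot2^{g-1}$.
\end{proof}

\begin{remark}
Theorem~\ref{thm:main} can also be read in the other direction. By \cite{Ha1}, the virtual cohomological dimension of $\Mod$ is $4g-5$ if $n=0$, and $4g-4+n$ if $n>0$. Hence $H_p(\Godd_{g,n})=0$ for $p<2g-1$ in the first case, and for $p<2g-2+n$ in the second. The same argument was given for the even complex in \cite{CGP1}.
\end{remark}

\section{Theta-characteristics on abelian varieties}

For $q$ even or odd respectively, let $\cA_g^\pm=[\mathbb H_g/\Sp(q)]$ be the moduli stack of principally polarized abelian varieties with a symmetric theta divisor of that parity. Its dimension is $e=g(g+1)/2$. The character $\chi$ defines a local system $\LL$ on it, and $\Ht^*$ now refers to weight $2e$.

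\begin{Thm}\label{thm:av}
Let $k\in\{1,2,3\}$. For every $j$ we have
\[
\Ht^{e+j}(\cA_g^+;\LL^k)\cong H^j\bigl(\GL_g(\ZZ);{\det}^{\,k+g+1}\bigr)
\qquad\text{and}\qquad
\Ht^{e+j}(\cA_g^-;\LL^k)=0.
\]
In particular, $\Ht^{e+j}(\cA_g^+;\LL\oplus\LL^2)\cong H^j(\SL_g(\ZZ);\CC)$.
\end{Thm}

\begin{proof}
For a saturated isotropic sublattice $W\subset H$, let $\Omega(W)\subset\Sym^2(W\otimes\RR)$ be the cone of positive definite elements. Choose an admissible decomposition into smooth cones, as in \cite[Ch.~IV]{FC}. It gives an $\Sp(H)$-invariant family of cones whose relative interiors partition $\bigsqcup_W\Omega(W)$. Let $D_*$ be its chain complex, graded by the dimension of the cones and including the zero cone.

The principal congruence subgroup $\Gamma(8)$ lies in the kernel of $\chi$ \cite[Ch.~V, \S1]{Ig}. The toroidal compactification of $\mathbb H_g/\Gamma(8)$ is smooth with normal crossings boundary, and its strata correspond to the $\Gamma(8)$-orbits of cones, with branches corresponding to rays \cite[Ch.~IV]{FC}. As in Proposition~\ref{prop:curves}, we deduce from \eqref{eq:CGP} that
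\[
\Ht^{2e-p}(\cA_g^\pm;\LL^k)\cong H_p\bigl((D_*\otimes\CC_k)_{\Sp(q)}\bigr).
\]

Consider a cone with relative interior in $\Omega(W)$. Suppose that $q(v)=1$ for some $v\in W^\perp$. After dividing $v$ by an odd integer, we may take it primitive. The transvection $t_v$ fixes $W$, and hence the cone, pointwise. By Lemma~\ref{lem:chi}\eqref{chi1} the cone contributes zero. If instead $q$ vanishes on $W^\perp$, then $W^\perp$ is isotropic modulo $2$ by \eqref{eq:q}. Its rank is then at most $g$, so $W=W^\perp$ is a Lagrangian on which $q$ vanishes. This cannot happen when $q$ is odd, which proves the vanishing for $\cA_g^-$.

Let $q$ be even, and let $\Lambda$ be a Lagrangian on which it vanishes. Extend any basis $a_1,\dots,a_g$ of $\Lambda$ to a symplectic basis. Replacing $b_i$ by $b_i+a_i$ whenever $q(b_i)=1$, we obtain a symplectic basis on which $q$ vanishes. Thus $\Sp(q)$ acts transitively on these Lagrangians, and the stabilizer of $\Lambda$ surjects onto $\GL(\Lambda)$. On this stabilizer $\chi$ is the determinant, by Lemma~\ref{lem:chi}\eqref{chi2}. Therefore
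\[
(D_*\otimes\CC_k)_{\Sp(q)}\cong(D'_*\otimes{\det}^k)_{\GL(\Lambda)},
\]
where $D'_*$ is spanned by the cones with relative interior in $\Omega(\Lambda)$, and faces lying outside $\Omega(\Lambda)$ are dropped from the differential.

The relative interiors of these cones divide the contractible manifold $\Omega(\Lambda)$, of dimension $e$, into open cells. The group $\GL(\Lambda)$ permutes the cells with finitely many orbits and finite stabilizers. So the last complex computes the Borel--Moore homology of the orbifold $[\Omega(\Lambda)/\GL(\Lambda)]$ with coefficients in $\det^k$. The orientation character of $\Sym^2(\Lambda\otimes\RR)$ is $\det^{g+1}$. By Poincar\'e duality, the homology in degree $p$ is $H^{e-p}(\GL_g(\ZZ);\det^{k+g+1})$, and we set $j=e-p$.

The last assertion holds because $H^j(\SL_g(\ZZ);\CC)$ is the direct sum of $H^j(\GL_g(\ZZ);\CC)$ and $H^j(\GL_g(\ZZ);\det)$.
\end{proof}

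\begin{remark}
For $g=2$ and $k=3$, Theorems~\ref{thm:main} and~\ref{thm:av} each give a one-dimensional space in degree $3$. The first comes from the graph with two vertices joined by three edges, and the second from $H^0(\GL_2(\ZZ);\CC)$. Both are spanned by the classical form
\[
\theta_q(0,\tau)^6\,d\tau_{11}\wedge d\tau_{12}\wedge d\tau_{22}.
\]
Indeed, it transforms by $\chi^3$. It has logarithmic poles, and its residue at a non-effective stratum of dimension zero does not vanish, because $\theta_q$ tends to $1$ there.
\end{remark}

\end{document}
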